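\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}

\begin{document}
\baselineskip=15pt
\title[Irrationality of quotient varieties in every degree]{Irrationality of quotient varieties \\ via unramified cohomology of every degree}
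\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
The unramified cohomology groups of the quotient variety of a faithful complex representation of a finite group obstruct its stable rationality. The group in degree $2$ is the Bogomolov multiplier, and Peyre showed that degree $3$ gives a further obstruction. We prove that every degree gives a further obstruction. For each $n \geq 2$, we construct a $2$-group of nilpotency class $2$ whose unramified cohomology vanishes in all positive degrees below $n$ and equals $\ZZ/2$ in degree $n$. For each odd prime $p$, we construct a finite group with the same property and $\ZZ/p$ in place of $\ZZ/2$. The main tool is that quadric bundles with monomial coefficients, and similar bundles of Rost's norm varieties, are stably birational to quotient varieties of finite groups.
\end{abstract}
\maketitle

\section{Introduction}

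\subsection{The rationality problem}

Let $G$ be a finite group and $V$ a faithful complex representation of $G$. {\em Noether's problem} asks whether the field $\CC(V)^G$ is purely transcendental over $\CC$. One may also ask whether it is {\em stably rational}, which means that it becomes purely transcendental after adjoining some variables. A still weaker property is {\em retract rationality}, which amounts to the existence of a generic Galois extension with group $G$. The last two properties depend only on $G$ (see \cite{CTS07}).

\subsection{Unramified cohomology}

Artin and Mumford \cite{AM72} used the Brauer group to show that unirational varieties need not be stably rational. Colliot-Th\'el\`ene and Ojanguren \cite{CTO89} placed this invariant in an infinite sequence. For a finitely generated extension $L/K$ of fields containing $\CC$, set
\[
\HH^i_{nr}(L/K, \QQ/\ZZ) = \bigcap_{v} \ker \left( \HH^i(L, \QQ/\ZZ) \xrightarrow{\partial_v} \HH^{i-1}(\kappa_v, \QQ/\ZZ) \right),
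\]
where $v$ runs over the discrete valuations of $L$ that are trivial on $K$. If $L/K$ is retract rational, this group equals $\HH^i(K, \QQ/\ZZ)$ (see \cite{CT95, Mer08}). Every finite group thus comes with a sequence of obstructions
\[
\HH^i_{nr}(G) := \HH^i_{nr}(\CC(V)^G/\CC, \QQ/\ZZ), \qquad i \geq 1.
\]

\subsection{Counterexamples to Noether's problem}

The group $\HH^1_{nr}(G)$ is always trivial. Saltman \cite{Sal84} gave the first counterexamples to Noether's problem over $\CC$ by finding groups of order $p^9$ with $\HH^2_{nr}(G) \neq 0$. Bogomolov \cite{Bog87} described $\HH^2_{nr}(G)$ in terms of the Schur multiplier, and it is now called the {\em Bogomolov multiplier} $\B_0(G)$. Jezernik and S\'anchez \cite{JS18} studied it on the moduli space of $p$-groups of nilpotency class $2$ and proved that it is non-trivial for log-generic $p$-groups, $p$ odd.

The Bogomolov multiplier does not detect all counterexamples. Peyre \cite{Pey08} constructed groups of order $p^{12}$, $p$ odd, with $\HH^2_{nr}(G) = 0$ and $\HH^3_{nr}(G) \neq 0$. Hoshi, Kang and Yamasaki \cite{HKY16, HKY20} found smaller ones. As far as we know, no finite group has been shown to have its first obstruction in a degree greater than $3$.

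\subsection{Higher degrees}

More is known for general unirational varieties. Building on the quadric bundles of \cite{CTO89} and Peyre \cite{Pey93}, Asok \cite{Aso13} constructed for every $n \geq 2$ a unirational variety whose unramified cohomology starts in degree $n$, with a $2$-torsion class. Further quadric bundles with classes of high degree are due to Schreieder \cite{Sch19}.

One can hope to transfer such classes to groups by passing to a large finite quotient of the absolute Galois group. Over algebraic closures of finite fields, this was carried out by Bogomolov and Tschinkel \cite{BT17}. The procedure gives no control of the remaining unramified cohomology of the group. In degrees $2$ and $3$, such control comes from formulae in group cohomology, and these are not available in higher degrees.

\subsection{Contributions and reader's guide}

We show that {\em the first obstruction to Noether's problem can lie in any degree $n \geq 2$}. This already happens for groups of nilpotency class $2$ (Theorem \ref{t:two}).

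\begin{theorem*}[$p = 2$]
For every $n \geq 2$, there is a group $G$ of order $2^{2^n + 4n - 3}$, nilpotency class $2$ and exponent $4$ such that
\[
\HH^i_{nr}(G) = 0 \quad \text{for } 0 < i < n
\qquad \text{and} \qquad
\HH^n_{nr}(G) \cong \ZZ/2.
\]
\end{theorem*}

The first obstruction can also be of any odd prime order (Theorem \ref{t:odd}).

\begin{theorem*}[$p > 2$]
For every odd prime $p$ and every $n \geq 2$, there is a finite group $G$ such that
\[
\HH^i_{nr}(G) = 0 \quad \text{for } 0 < i < n
\qquad \text{and} \qquad
\HH^n_{nr}(G) \cong \ZZ/p.
\]
\end{theorem*}

In both cases the vanishing is universal. Over every extension of the ground field, all unramified classes of degree less than $n$ are constant.

\begin{corollary*}
There is no integer $N$ such that the vanishing of $\HH^i_{nr}(G)$ for $0 < i \leq N$ implies that $\CC(V)^G$ is retract rational, even for $2$-groups of nilpotency class $2$.
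\end{corollary*}

We never compute the cohomology of these groups. Instead, we identify their quotient varieties, up to stable birational equivalence, with fibrations whose unramified cohomology is accessible. For $p = 2$, this rests on the following result (Theorem~\ref{t:quadrics}).

\begin{theorem*}[Quadrics]
Take finitely many diagonal quadratic forms over $\CC(t_1, \dots, t_d)$, each of dimension at least $3$, whose coefficients are monomials in the $t_i$. The function field of the product of their quadrics is stably isomorphic to $\CC(V)^G$ for a faithful representation $V$ of a $2$-group $G$ of nilpotency class at most $2$.
\end{theorem*}

In Section \ref{s:overture} we recall the norm varieties that split a symbol of degree $n$ (Subsection \ref{ss:norm}), and deduce from known results that they do not change unramified cohomology below degree $n$ (Subsection \ref{ss:relative}). The deep input of the paper is collected here. It comes from the proof of the Bloch--Kato conjecture by Rost and Voevodsky, and from work of Merkurjev--Suslin and Karpenko--Merkurjev.

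\smallskip

In Section \ref{s:extensions} we realize fibrations over a quotient variety by group extensions. The starting point is the link between central extensions and Severi--Brauer varieties that underlies Saltman's examples (Subsection \ref{ss:sb}). We extend it to diagonal quadrics by breaking them into conics (Subsection \ref{ss:quadrics}), and to norm varieties by using wreath products (Subsection \ref{ss:wreath}).

\smallskip

In Section \ref{s:symbol} we construct a symbol over a rational function field that is a sum of two classes with disjoint ramification (Subsection \ref{ss:base}). This way of producing unramified classes is due to \cite{AM72, CTO89}. Our symbol is chosen so that Section \ref{s:extensions} applies to it. We compute the unramified cohomology of the resulting fibration up to degree $n$ (Subsections \ref{ss:residues} and \ref{ss:computation}).

\smallskip

In Section \ref{s:groups} we construct the groups. We end by showing that for $p = 2$, zero-cycles over fields of cohomological dimension at most $n - 2$ do not detect irrationality either (Subsection \ref{ss:cycles}).

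\smallskip

Two questions are left open. For odd $p$ and $n \geq 3$, our groups involve the symmetric group $S_p$, and we do not know whether $p$-groups can be used for all $n$. We also do not decide whether the vanishing of $\HH^i_{nr}(G)$ for {\em all} $i > 0$ implies retract rationality.

\section{Overture}
\label{s:overture}

\noindent This section fixes the notation and collects what we need about norm varieties.

\subsection{Symbols and residues}

All fields contain $\CC$, so we omit Tate twists in Galois cohomology. Fix a prime $p$ and write
\[
\HH^i(K) = \HH^i(K, \QQ_p/\ZZ_p), \qquad \HH^i_{nr}(L/K) = \HH^i_{nr}(L/K, \QQ_p/\ZZ_p).
\]
By the norm residue theorem \cite{Voe11}, the group $\HH^i(K, \ZZ/p)$ injects into $\HH^i(K)$. In this way we regard a symbol $(a_1, \dots, a_i)$ modulo $p$, with $a_j \in K^*$, as an element of $\HH^i(K)$. Since $-1$ is a $p$-th power, symbols are alternating.

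We use the following standard facts (see \cite{BO74, CT95, Mer08}). Let $\Hs^i$ be the Zariski sheaf associated to \'etale cohomology of degree $i$ with coefficients in $\QQ_p/\ZZ_p$. Its sections over a smooth $K$-variety $X$ are the classes in $\HH^i(K(X))$ with no residue along any prime divisor of $X$. If $X$ is an affine space, these are the constant classes. If $X$ is projective, they form the group $\HH^i_{nr}(K(X)/K)$, and evaluating them on zero-cycles respects rational equivalence. The group $\HH^i_{nr}(L/K)$ does not change when variables are adjoined to $L$.

\subsection{Norm varieties} \label{ss:norm}

Let $\sigma = (a_1, \dots, a_n) \in \HH^n(K)$ with $n \geq 2$. We attach to it a smooth projective geometrically integral $K$-variety $Z$, called its {\em norm variety}.

For $p = 2$, let $Z$ be the quadric of the Pfister neighbour
\begin{equation} 
\end{equation}
\begin{equation} \label{e:neighbour}
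\langle 1, -a_1 \rangle \otimes \dots \otimes \langle 1, -a_{n-1} \rangle \perp \langle -a_n \rangle.
\end{equation}

For odd $p$ we use Rost's construction. Given a geometrically integral quasiprojective $K$-variety $Y$ and $a \in K^*$, set
\[
T_a = \{ \omega_1 \cdots \omega_p = a \} \subseteq \Aff^p, \qquad W(Y, a) = (Y^p \times T_a)/S_p.
\]
Over a general point of the symmetric power $Y^p/S_p$, this is the variety of elements of norm $a$ in the corresponding \'etale algebra of degree $p$. Let $Z_2$ be the Severi--Brauer variety of the symbol algebra $(a_1, a_2)$, let $Z_j$ be a smooth projective model of $W(Z_{j-1}, a_j)$, and put $Z = Z_n$. This is the {\em standard norm variety} of \cite{SJ06, KM13}.

Let $\XX$ be the \v{C}ech simplicial scheme of $Z$, with terms $Z, Z^2, Z^3, \dots$. The next theorem lists the results we quote.

\begin{theorem} \label{t:quoted}
Suppose $\sigma \neq 0$, and let $L/K$ be a field extension.
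\begin{enumerate}
\item We have $\sigma_L = 0$ if and only if $Z_L$ has a closed point of degree prime to $p$.
\item If $Z(L) \neq \emptyset$, then $\deg \colon \CH_0(Z_L) \otimes \ZZ_{(p)} \to \ZZ_{(p)}$ is an isomorphism.
\item For $0 \leq w \leq n-1$ and $j > w$, the motivic cohomology group $\HH^j(\XX, \ZZ_{(p)}(w))$ is zero, with the exception of $\HH^{n+1}(\XX, \ZZ_{(p)}(n-1)) \cong \ZZ/p$.
\end{enumerate}
\end{theorem}

For $p = 2$, part (1) follows from the Milnor conjecture \cite{OVV07} and Springer's theorem, and part (2) holds because isotropic quadrics are rational. For odd $p$, part (1) is due to Rost (see \cite{SJ06}) and part (2) is the $A$-triviality theorem of Karpenko and Merkurjev \cite[Section 5]{KM13}. By (1), the motive of $\XX$ with $\ZZ_{(p)}$-coefficients depends only on $\sigma$. Part (3) is the low weight range of its cohomology, as computed by Merkurjev and Suslin \cite[Theorem 1.15]{MS10}.

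\subsection{Unramified cohomology of a norm variety} \label{ss:relative}

The following is a standard consequence. For quadrics, see Kahn and Sujatha \cite{KS00}.

\begin{proposition} \label{p:relative}
Suppose $\sigma \neq 0$. The map $\HH^i(K) \to \HH^i_{nr}(K(Z)/K)$ is bijective for $i < n$. For $i = n$, it is surjective and its kernel is generated by $\sigma$.
\end{proposition}
\proof
The case $i = 0$ is clear, so let $1 \leq i \leq n$. Consider the map from the motivic complex $\ZZ_{(p)}(i-1)$ to the derived pushforward of its \'etale version. By the Beilinson--Lichtenbaum form of the norm residue theorem \cite{Voe11}, its cone has no cohomology sheaves in degrees at most $i$, and has the sheaf $\Hs^i$ in degree $i + 1$. The \'etale cohomology of $\XX$ is that of $K$, and $\HH^{i+1}_{et}(K, \ZZ_{(p)}(i-1)) = \HH^i(K)$. We obtain an exact sequence
\[
0 \to \HH^{i+1}(\XX, \ZZ_{(p)}(i-1)) \to \HH^i(K) \to \HH^0(\XX, \Hs^i) \to \HH^{i+2}(\XX, \ZZ_{(p)}(i-1)).
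\]

The group $\HH^0(\XX, \Hs^i)$ consists of the classes in $\HH^i_{nr}(K(Z)/K)$ whose two pullbacks to $L = K(Z \times Z)$ agree. These pullbacks are the values of the class at two $L$-points of $Z$. The two points are equal in $\CH_0(Z_L) \otimes \ZZ_{(p)}$ by Theorem \ref{t:quoted} (2). Hence $\HH^0(\XX, \Hs^i) = \HH^i_{nr}(K(Z)/K)$.

By Theorem \ref{t:quoted} (3), the last term of the sequence is zero. The first term is zero for $i < n$ and has order $p$ for $i = n$. In the latter case the kernel contains $\sigma \neq 0$ by Theorem \ref{t:quoted} (1).
\endproof

\section{Via group extensions}
\label{s:extensions}

\noindent A surjection of finite groups gives a fibration of their quotient varieties. In this section we construct surjections for which the generic fibre is a prescribed variety, up to stable birational equivalence.

\subsection{Realizing a variety}

We will use the {\em no-name lemma} (see \cite{CTS07}). It says that if a finite group $H$ acts faithfully on a field $L$ and semilinearly on the $L$-span of variables $z_1, \dots, z_m$, then $L(z_1, \dots, z_m)^H$ is purely transcendental over $L^H$.

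Fix a finite group $H$ with a faithful representation $U$, and set
\[
E = \CC(U), \qquad F = E^H.
\]
Call $a \in F^*$ a {\em Kummer element} if $a = \theta^p$ for some $\theta \in E$. In this case $H$ acts on $\theta$ through a character $\chi_a \colon H \to \mu_p$.

Let $G \to H$ be a surjection of finite groups with kernel $N$, and let $V$ be a representation of $G$ on which $N$ acts faithfully. Then $U \oplus V$ is a faithful representation of $G$, and its field of invariants is $E(V)^G$. We say that $G$ {\em realizes} a geometrically integral $F$-variety $Y$ if, for some such $V$, the fields $E(V)^G$ and $F(Y)$ are stably isomorphic over $F$.

Note that $E(V)^G = E(V/N)^H$ is the function field of the $F$-form of $V/N$ obtained by Galois descent along $E/F$. Descent commutes with products. So if $G_1, \dots, G_r$ realize $Y_1, \dots, Y_r$, then the fibre product $G_1 \times_H \dots \times_H G_r$ realizes $Y_1 \times \dots \times Y_r$, using the direct sum of the representations.

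\subsection{Severi--Brauer varieties} \label{ss:sb}

\begin{lemma} \label{l:sb}
Let $a, b$ be Kummer elements. The Severi--Brauer variety of the symbol algebra $(a, b)$ is realized by a central extension of $H$ by $\mu_p$.
\end{lemma}
\proof
Choose $P, Q \in \GL_p(\CC)$ with $P^p = Q^p = 1$ and $PQ = \zeta QP$, where $\zeta$ is a primitive $p$-th root of unity. Let $\Theta = \langle P, Q \rangle$. Under conjugation, $\Theta$ scales $P$ and $Q$ by two characters. Their inverses give a surjection $\Theta \to \mu_p^2$ whose kernel is the group of scalars $\mu_p$. Let $G$ be the pullback of $\Theta$ along $(\chi_a, \chi_b) \colon H \to \mu_p^2$, acting on $V = \CC^p$ through $\Theta$.

If $z$ is a linear coordinate on $V$, then $E(V)^{\mu_p} = E(\PP(V))(z^p)$. By the no-name lemma, $E(V)^G$ is purely transcendental over $E(\PP(V))^H$. The latter is the function field of the Severi--Brauer variety of the algebra $M_p(E)^H$. This algebra is generated by $a^{1/p} P$ and $b^{1/p} Q$, so it is the symbol algebra $(a,b)$.
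\endproof

\subsection{Quadrics} \label{ss:quadrics}

A quadric of large dimension splits no Brauer class of its base field, so Lemma \ref{l:sb} does not apply to it directly. We get around this by enlarging $H$.

\begin{theorem} \label{t:quadrics}
Let $q_1, \dots, q_r$ be diagonal quadratic forms over $\CC(t_1, \dots, t_d)$ of dimensions $m_1, \dots, m_r \geq 3$, whose coefficients are monomials in the $t_i$. The function field of the product of their quadrics is stably isomorphic over $\CC$ to the field of invariants of a faithful representation of a group $G$. Here $G$ is a central extension of one elementary abelian $2$-group by another, and
\[
\log_2 |G| = d + \sum_{j=1}^r (2 m_j - 5).
\]
\end{theorem}
\proof
Constants are squares, so we may ignore signs. Suppose that one of the forms, say $q = \langle c_1, \dots, c_m \rangle$, has dimension $m \geq 4$. Adjoin a new variable $t$ and replace $q$ by the two forms
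\[
q' = \langle c_1, c_2, -t \rangle, \qquad q'' = \langle t, c_3, \dots, c_m \rangle.
\]
We claim that this only adjoins one variable to the function field of the product.

Let $K$ be the function field of the product of the other quadrics. The conic of $q'$ has the affine equation $c_1 z_1^2 + c_2 z_2^2 = t$, so its function field over $K(t)$ is $K(z_1, z_2)$. Over this field, the quadric of $q''$ has the affine equation
\[
(c_1 z_1^2 + c_2 z_2^2) z_0^2 + c_3 z_3^2 + \dots + c_{m-1} z_{m-1}^2 + c_m = 0.
\]
Replace $z_1, z_2$ by the coordinates $z_0 z_1, z_0 z_2$. The equation becomes the affine equation of $q$, and $z_0$ is a free variable. This proves the claim.

By repeating this step, we trade each $q_j$ for $m_j - 3$ new variables and $m_j - 2$ ternary forms with monomial coefficients. Let $t_1, \dots, t_D$ be all the variables. Take $p = 2$ and let $H = \mu_2^D$ act diagonally on $\CC^D$, so that $F = \CC(t_1, \dots, t_D)$ and all monomials are Kummer elements. Each of our conics is the Severi--Brauer variety of a quaternion algebra with monomial entries. By Lemma \ref{l:sb}, it is realized by a central extension of $H$ by $\mu_2$. The fibre product of these extensions is the required group.
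\endproof

\subsection{Norm varieties} \label{ss:wreath}

Now let $p$ be odd. The group $S_p$ acts faithfully on $T_a$. By the no-name lemma, $W(Y \times \Aff^1, a)$ is therefore birational to $W(Y, a) \times \Aff^p$. So the stable birational class of $W(Y, a)$ depends only on $a$ and the stable birational class of $Y$. Moreover, elementary symmetric functions identify $T_a / S_p$ with $\Aff^{p-1}$, whence
\begin{equation} \label{e:rational}
Y \text{ is stably rational} \quad \Longrightarrow \quad W(Y,a) \text{ is stably rational}.
\end{equation}

\begin{theorem} \label{t:wreath}
Let $a_1, \dots, a_n$ be Kummer elements, $n \geq 2$. The norm variety of $(a_1, \dots, a_n)$ is realized by a finite group.
\end{theorem}
\proof
By Lemma \ref{l:sb} and induction, it suffices to show the following. If $G$ realizes $Y$ and $a = \theta^p$ is a Kummer element, then some group realizes $W(Y, a)$. By the above, we may assume that $F(Y) = E(V)^G$. Set
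\[
G_0 = \left\{ (g_1, \dots, g_p, \zeta_1, \dots, \zeta_p) \in G^p \times \mu_p^p \; \middle| \;
\begin{array}{l} \text{all $g_k$ have the same image $h \in H$,} \\ \zeta_1 \cdots \zeta_p = \chi_a(h) \end{array} \right\}
\]
and $G' = G_0 \rtimes S_p$. This group surjects onto $H$. Let it act on $V' = V^p \oplus \CC^p$, where $\zeta_k$ multiplies the $k$-th coordinate function $z_k$ of $\CC^p$, and $S_p$ permutes the factors of both summands. The kernel of $G' \to H$ acts faithfully on $V'$.

The elements
\[
t = z_1 \cdots z_p / \theta, \qquad \omega_k = z_k^p / t
\]
of $E(V')$ are fixed by $G_0$, and $\omega_1 \cdots \omega_p = a$. Consider the subgroup of $G_0$ on which all $g_k$ are trivial. Its fixed field is generated over $E(V^p)$ by the powers $z_k^p$ and the product $z_1 \cdots z_p$. It is therefore equal to $E(V^p)(t, \omega_1, \dots, \omega_{p-1})$. The group $G_0$ acts on $E(V^p)$ through $G \times_H \dots \times_H G$, with fixed field $F(Y^p)$. Hence
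\[
E(V')^{G_0} = F(Y^p \times T_a)(t).
\]
Finally, $S_p$ fixes $t$ and permutes the factors $Y$ and the elements $\omega_k$. We conclude that $E(V')^{G'} = F(W(Y,a))(t)$.
\endproof

\section{A symbol in two pieces}
\label{s:symbol}

\noindent We now choose the symbol and compute the unramified cohomology of the total space of its norm variety. Fix $n \geq 2$. The indices $1, \dots, n$ are read cyclically.

\subsection{The base} \label{ss:base}

Set
\[
I = \{ (0,0), (1,0), (0,1) \} \ \text{ if $p = 2$}, \qquad I = \{ 0, \dots, p-1 \}^2 \ \text{ if $p > 2$}.
\]
Let $S$ be the complex affine space with coordinates $y_j$ and $w_{j,k,l}$, where $1 \leq j \leq n$ and $(k,l) \in I$. Put $F = \CC(S)$ and choose roots $\eta_j = y_j^{1/p}$. Define
\begin{equation} \label{e:x}
x_j = \prod_{(\zeta, \zeta') \in \mu_p^2} \; \sum_{(k,l) \in I} w_{j,k,l} \, (\zeta \eta_j)^k (\zeta' \eta_{j+1})^l.
\end{equation}
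This is a polynomial on $S$. It is monic in $w_{j,0,0}$, and its linear factors are distinct and Galois conjugate over $\CC(y_1, \dots, y_n)$. So it is irreducible. Since $x_j$ is a norm from $F(\eta_j, \eta_{j+1})$, we have
\begin{equation} \label{e:relations}
(x_j, y_j) = (x_j, y_{j+1}) = 0 \quad \text{in } \HH^2(F, \ZZ/p).
\end{equation}
Consider the symbols
\[
\alpha = (x_1, \dots, x_n), \qquad \beta = (y_1, \dots, y_n), \qquad \sigma = (x_1 y_1, \dots, x_n y_n),
\]
and let $Z$ be the norm variety of $\sigma$ over $F$.

Two points of $S$ will play a role. Let $P_\alpha$ be a point at which every $y_j$ equals $1$ and, for every $j$, exactly one factor of \eqref{e:x} vanishes. The polynomials $x_j$ involve disjoint sets of the variables $w$, so they are part of a regular system of parameters at $P_\alpha$. Let $P_\beta$ be a point at which every $y_j$ equals $0$ and every $w_{j,0,0}$ equals $1$. There the $y_j$ are part of a regular system of parameters and every $x_j$ equals $1$.

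\begin{lemma} \label{l:sum}
We have $\sigma = \alpha + \beta$. For every field $K \supseteq \CC$, the classes $\alpha, \beta \in \HH^n(K(S))$ are linearly independent over $\ZZ/p$.
\end{lemma}
\proof
Expand $\sigma$ by multilinearity. In a term other than $\alpha$ and $\beta$, some entry $x_j$ is cyclically followed by $y_{j+1}$. Such a term is zero by \eqref{e:relations}.

Take $n$ successive residues along the parameters $x_1, \dots, x_n$ at $P_\alpha$. This sends $\alpha$ to $\pm 1 \in \ZZ/p$ and $\beta$ to $0$. The same operation with $y_1, \dots, y_n$ at $P_\beta$ sends $\alpha$ to $0$ and $\beta$ to $\pm 1$.
\endproof

\begin{lemma} \label{l:unramified}
The image of $\alpha$ in $\HH^n(F(Z))$ is unramified over $\CC$.
\end{lemma}
\proof
Let $v$ be a discrete valuation of $F(Z)$. If every $v(x_j)$ is divisible by $p$, then $\partial_v \alpha = 0$. Suppose that some $v(x_j)$ is prime to $p$, and let $y$ be either $y_j$ or $y_{j+1}$. Modulo $p$-th powers, we can write $y = x_j^m u$ with $u$ a unit. Then $(x_j, u) = 0$ by \eqref{e:relations}. Taking the residue shows that $u$ is a $p$-th power in the residue field, and hence in the completion at $v$.

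In the completion, both $y_j$ and $y_{j+1}$ are thus powers of $x_j$ modulo $p$-th powers. So $\beta$ vanishes there. As $\alpha = -\beta$ over $F(Z)$, we again get $\partial_v \alpha = 0$.
\endproof

\subsection{Descending the residues} \label{ss:residues}

Let $K \supseteq \CC$ be a field and write $F_K = K(S)$. We now bound the ramification of a class on $F_K$ that becomes unramified on $F_K(Z)$. The argument needs no knowledge of the degenerate fibres of $Z$.

\begin{lemma} \label{l:residues}
Let $\xi \in \HH^i(F_K)$ with $1 \leq i \leq n$, and suppose that its image lies in $\HH^i_{nr}(F_K(Z)/K)$. Let $v$ be a discrete valuation of $F_K$ that is trivial on $K$. If $i < n$, then $\partial_v \xi = 0$. If $i = n$, then $\partial_v \xi$ is an integer multiple of $\partial_v \sigma$.
\end{lemma}
\proof
Write the completion of $F_K$ as $\kappa(\!(\pi)\!)$. We first find an extension $\kappa'/\kappa$ with two properties:
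\begin{enumerate}
\item[(a)] $\sigma$ vanishes over $\kappa'(\!(\pi)\!)$;
\item[(b)] the kernel of $\HH^{i-1}(\kappa) \to \HH^{i-1}(\kappa')$ is zero if $i < n$, and is contained in $\ZZ \cdot \partial_v \sigma$ if $i = n$.
\end{enumerate}
If $\sigma$ vanishes over $\kappa(\!(\pi)\!)$, take $\kappa' = \kappa$. Otherwise there are two cases.

Suppose that all entries of $\sigma$ have valuation divisible by $p$. Over the completion, $\sigma$ is then a non-zero symbol $(u_1, \dots, u_n)$ with $u_j \in \kappa^*$. Let $\kappa'$ be the function field of its norm variety over $\kappa$. By Proposition \ref{p:relative}, the map in (b) is injective.

Suppose that some entry $a$ has valuation prime to $p$. Multiplying the other entries by powers of $a$, we get $\sigma = \pm (a, u_2, \dots, u_n)$ with $u_j \in \kappa^*$. The symbol $\rho = (u_2, \dots, u_n)$ is non-zero, and $\partial_v \sigma = \pm v(a) \rho$. For $n \geq 3$, let $\kappa'$ be the function field of the norm variety of $\rho$. Then (a) holds, and (b) follows from Proposition \ref{p:relative}. For $n = 2$, take $\kappa' = \kappa(u_2^{1/p})$.

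By (a) and Theorem \ref{t:quoted} (1), the variety $Z$ has a point over an extension $L$ of $\kappa'(\!(\pi)\!)$ of finite degree prime to $p$. Let $\mathcal{O}_L$ be the valuation ring of $L$. By resolution of singularities, there is a smooth projective $K$-variety $X$ with an open subset that is fibred over an open subset of $S_K$ with generic fibre $Z_{F_K}$. By assumption, $\xi$ defines a global section of $\Hs^i$ on $X$. The $L$-point extends to a morphism $\Spec \mathcal{O}_L \to X$. Pulling back the section shows that $\xi_L$ comes from the \'etale cohomology of $\mathcal{O}_L$, so its residue is zero.

This residue is the image of $\partial_v \xi$ multiplied by the ramification index of $L/\kappa'(\!(\pi)\!)$. Both the ramification index and the residue degree are prime to $p$. Hence $\partial_v \xi$ vanishes over $\kappa'$, and (b) completes the proof.
\endproof

\subsection{Cohomology of the total space} \label{ss:computation}

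\begin{theorem} \label{t:total}
For every field $K \supseteq \CC$ and every $i < n$, the map
\[
\HH^i(K) \to \HH^i_{nr}(F_K(Z)/K)
\]
is an isomorphism. The group $\HH^n_{nr}(F(Z)/\CC)$ has order $p$ and is generated by $\alpha$.
\end{theorem}
\proof
By Lemma \ref{l:sum}, we have $\sigma \neq 0$ over $F_K$. A class that is unramified over $K$ is also unramified over $F_K$. If its degree is $i \leq n$, then by Proposition \ref{p:relative} it is the image of some $\xi \in \HH^i(F_K)$.

Let $i < n$. By Lemma \ref{l:residues}, the class $\xi$ has no residues on the affine space $S_K$, so it comes from $\HH^i(K)$. The maps $\HH^i(K) \to \HH^i(F_K) \to \HH^i(F_K(Z))$ are both injective. This proves the first statement.

Now let $i = n$ and $K = \CC$. Among the prime divisors of $S$, the class $\alpha$ can ramify only along the divisors $x_j = 0$, and $\beta$ only along the divisors $y_j = 0$. By Lemma \ref{l:residues}, there are $c_j, d_j \in \ZZ/p$ such that
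\[
\partial_{x_j} \xi = c_j \, \partial_{x_j} \alpha, \qquad \partial_{y_j} \xi = d_j \, \partial_{y_j} \beta,
\]
and $\xi$ has no other residues on $S$. After subtracting $c_1 \alpha + d_1 \beta$, we may assume that $c_1 = d_1 = 0$.

For $j \neq 1$, let $D$ be the component of $x_1 = x_j = 0$ through $P_\alpha$. The Gersten sequence is a complex, so the second residues of $\xi$ at $D$ add up to zero. Only the divisor $x_j = 0$ contributes, and we obtain
\[
c_j \cdot (x_2, \dots, x_{j-1}, x_{j+1}, \dots, x_n) = 0 \quad \text{in } \HH^{n-2}(\CC(D)).
\]
For $n = 2$, the empty symbol is $1 \in \ZZ/p$. In general, the entries are part of a regular system of parameters on $D$ at $P_\alpha$, so the symbol is non-zero. Hence $c_j = 0$. The same argument at $P_\beta$ gives $d_j = 0$. Thus $\xi$ has no residues on $S$, and so $\xi \in \HH^n(\CC) = 0$.

It follows that $\HH^n_{nr}(F(Z)/\CC)$ is contained in the image of $\langle \alpha, \beta \rangle$. By Proposition~\ref{p:relative} and Lemma \ref{l:sum}, this image is $\langle \alpha, \beta \rangle / \langle \alpha + \beta \rangle \cong \ZZ/p$. Its generator $\alpha$ is unramified by Lemma \ref{l:unramified}.
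\endproof

\section{The groups}
\label{s:groups}

\noindent It remains to recognize the field $F(Z)$ of Section \ref{s:symbol} as a field of invariants, and to account for the primes other than $p$.

\subsection{Other primes}

\begin{lemma} \label{l:other}
Suppose that $L/K$ has a finite extension $L'$ of $p$-power degree that is stably rational over $K$. Then $\HH^i(K, \QQ/\ZZ) \to \HH^i_{nr}(L/K, \QQ/\ZZ)$ is an isomorphism on $\ell$-primary parts for every prime $\ell \neq p$.
\end{lemma}
\proof
Constant classes inject into the cohomology of $L'$. An unramified $\ell$-primary class $\xi$ becomes equal over $L'$ to a constant $\ell$-primary class $c$. Corestriction shows that $\xi - c$ is killed by a power of $p$, so $\xi = c$.
\endproof

\subsection{Nilpotency class $2$}

\begin{theorem} \label{t:two}
For every $n \geq 2$, there is a group $G$ of order $2^{2^n + 4n - 3}$, nilpotency class $2$ and exponent $4$ with $\HH^n_{nr}(G) \cong \ZZ/2$, such that for every faithful representation $V$, every field $K \supseteq \CC$ and every $i < n$, we have
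\begin{equation} \label{e:universal}
\HH^i_{nr}(K(V)^G/K, \QQ/\ZZ) = \HH^i(K, \QQ/\ZZ).
\end{equation}
\end{theorem}
\proof
Take $2n$ variables $t_j, y_j$. Apply Theorem \ref{t:quadrics} to the $2n$ ternary forms
\[
\langle 1, -y_j, -t_j \rangle, \qquad \langle 1, -y_{j+1}, -t_j \rangle,
\]
together with the form \eqref{e:neighbour} for $a_j = t_j y_j$, which has dimension $2^{n-1} + 1$. We obtain a group $G$ with
\[
\log_2 |G| = 2n + 2n + (2^n - 3).
\]

Let us determine the function field of the product of the $2n$ conics. The two conics with index $j$ have the affine equations
\[
t_j = r^2 - y_j w_1^2 = s^2 - y_{j+1} w_2^2.
\]
Set $w_0 = r - s$. Then $r + s = (y_j w_1^2 - y_{j+1} w_2^2)/w_0$. So $r, s, t_j$ are rational functions of $y_j, y_{j+1}$ and the free variables $w_0, w_1, w_2$. Explicitly,
\[
(2 w_0)^2 \, t_j = (w_0^2 + y_j w_1^2 - y_{j+1} w_2^2)^2 - 4 y_j w_0^2 w_1^2 = \prod_{\pm, \pm} (w_0 \pm w_1 \eta_j \pm w_2 \eta_{j+1}).
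\]
After renaming the variables, the right hand side is the polynomial $x_j$ of \eqref{e:x}. The function field of the conics is therefore the field $F$ of Subsection \ref{ss:base}, and $t_j$ equals $x_j$ modulo squares. Over $F$, the remaining quadric is $Z$. Hence $\CC(V)^G$ is stably isomorphic to $F(Z)$, and this persists after extending scalars to $K$.

The $2$-primary parts of the claims about cohomology now follow from Theorem~\ref{t:total}. The other parts follow from Lemma \ref{l:other} with $L' = K(V)$. By construction, $G$ has class at most $2$ and exponent at most $4$. It is not abelian, since abelian groups have rational quotient varieties. So both bounds are attained.
\endproof

\begin{remark}
For $n = 2$, the group has order $2^9$ and is of the kind considered by Saltman. Its commutators satisfy a single indecomposable relation $v_1 \wedge v_2 + v_3 \wedge v_4$, which is also the basic example in \cite{JS18}. For $n = 4$, we get a group of order $2^{29}$ with $\B_0(G) = \HH^3_{nr}(G) = 0$ whose quotient varieties are not retract rational. As a function of $w_0^2$, $y_j w_1^2$ and $y_{j+1} w_2^2$, the polynomial $x_j$ is the conic tangent to the three coordinate lines that was used by Hassett, Pirutka and Tschinkel \cite{HPT18}.
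\end{remark}

\subsection{Odd primes}

\begin{theorem} \label{t:odd}
For every odd prime $p$ and every $n \geq 2$, there is a finite group $G$ with $\HH^n_{nr}(G) \cong \ZZ/p$, such that \eqref{e:universal} holds for every faithful representation $V$, every field $K \supseteq \CC$ and every $i < n$.
\end{theorem}
\proof
Let $\Gamma = \mu_p^n$ scale the variables $\eta_1, \dots, \eta_n$. Let $\Gamma_j = \mu_p^2$ be the quotient through which it acts on $\eta_j, \eta_{j+1}$. Take further variables $z_{j, \gamma}$ for $1 \leq j \leq n$ and $\gamma \in \Gamma_j$, and let $\Gamma$ permute them by translating $\gamma$. Let $A$ be the group of all scalings of the $z_{j,\gamma}$ by $p$-th roots of unity. The $p$-group $H = A \rtimes \Gamma$ acts faithfully and linearly on the variables of $E = \CC(\eta, z)$.

The field $E^A$ is generated by the $\eta_j$ and the $z_{j,\gamma}^p$. Define $w_{j,k,l}$ by the invertible linear substitution
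\[
z_{j,\gamma}^p = \sum_{(k,l) \in I} w_{j,k,l} \, \gamma(\eta_j^k \eta_{j+1}^l), \qquad \gamma \in \Gamma_j.
\]
The group $\Gamma$ permutes these equations, so it fixes their unique solution. Hence $E^H$ is generated by the $w_{j,k,l}$ and $y_j = \eta_j^p$. It is the field $F$ of Subsection \ref{ss:base}. We have $x_j = (\prod_\gamma z_{j,\gamma})^p$, so the entries $x_j y_j$ of $\sigma$ are Kummer elements. By Theorem \ref{t:wreath}, the variety $Z$ is realized by a finite group $G$. Thus $\CC(V)^G$ is stably isomorphic to $F(Z)$.

Theorem \ref{t:total} gives the $p$-primary parts of the claims. Over $E$, the Severi--Brauer variety $Z_2$ is a projective space. So $Z_E$ is stably rational by \eqref{e:rational}. The other parts follow from Lemma \ref{l:other} applied to the extension $K(\eta, z)(Z)$ of $F_K(Z)$, which has degree $|H|$.
\endproof

\subsection{Zero-cycles} \label{ss:cycles}

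Zero-cycles over extensions of the ground field give an obstruction that refines unramified cohomology (see \cite{Mer08}). For our $2$-groups, it too is trivial until the fields become large.

\begin{proposition}
Let $G$ be the group of Theorem \ref{t:two}, and let $X$ be a smooth projective model of $\CC(V)^G$. If $K \supseteq \CC$ has $2$-cohomological dimension at most $n - 2$, then $\deg \colon \CH_0(X_K) \to \ZZ$ is an isomorphism.
\end{proposition}
\proof
Let $S^\circ \subseteq S$ be the locus where all $x_j y_j$ are invertible. The quadric $Z$ extends to a smooth quadric bundle $\mathcal{Z} \to S^\circ$. Since $\CH_0$ is a stable birational invariant, we may take $X$ to be a smooth projective compactification of $\mathcal{Z}$. Every zero-cycle on $X_K$ is rationally equivalent to one supported on $\mathcal{Z}_K$. Fix $P_0 \in \mathcal{Z}(\CC)$. It suffices to show that for every finite extension $L/K$, every point $P_1 \in \mathcal{Z}(L)$ is rationally equivalent to $P_0$ on $X_L$.

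Choose an affine linear map $\Aff^1_L \to S_L$ sending $0$ and $1$ to the images of $P_0$ and $P_1$, and pull back $\mathcal{Z}$. We have $\HH^n(L(t), \ZZ/2) = 0$. By the Milnor conjecture \cite{OVV07}, all $n$-fold Pfister forms over $L(t)$ are hyperbolic. The generic fibre of the pullback is therefore an isotropic quadric. It is rational, so it satisfies weak approximation. Both $P_0$ and $P_1$ lie on smooth fibres, so there is a rational section passing through them. This section extends to a morphism $\PP^1_L \to X_L$ joining the two points.
\endproof

\begin{thebibliography}{HKY20}

\bibitem[AM72]{AM72} M. Artin, D. Mumford, {\em Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. (3) {\bf 25} (1972), 75--95.

\bibitem[Aso13]{Aso13} A. Asok, {\em Rationality problems and conjectures of Milnor and Bloch--Kato}, Compos. Math. {\bf 149} (2013), 1312--1326.

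\bibitem[BO74]{BO74} S. Bloch, A. Ogus, {\em Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 7} (1974), 181--201.

\bibitem[Bog87]{Bog87} F. A. Bogomolov, {\em The Brauer group of quotient spaces of linear representations}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 51} (1987), 485--516.

\bibitem[BT17]{BT17} F. Bogomolov, Y. Tschinkel, {\em Universal spaces for unramified Galois cohomology}, in: Brauer groups and obstruction problems, Progr. Math. {\bf 320}, Birkh\"auser, 2017.

\bibitem[CT95]{CT95} J.-L. Colliot-Th\'el\`ene, {\em Birational invariants, purity and the Gersten conjecture}, Proc. Sympos. Pure Math. {\bf 58}, Part 1 (1995), 1--64.

\bibitem[CTO89]{CTO89} J.-L. Colliot-Th\'el\`ene, M. Ojanguren, {\em Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. {\bf 97} (1989), 141--158.

\bibitem[CTS07]{CTS07} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, {\em The rationality problem for fields of invariants under linear algebraic groups (with special regards to the Brauer group)}, in: Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007, 113--186.

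\bibitem[HPT18]{HPT18} B. Hassett, A. Pirutka, Y. Tschinkel, {\em Stable rationality of quadric surface bundles over surfaces}, Acta Math. {\bf 220} (2018), 341--365.

\bibitem[HKY16]{HKY16} A. Hoshi, M. Kang, A. Yamasaki, {\em Degree three unramified cohomology groups}, J. Algebra {\bf 458} (2016), 120--133.

\bibitem[HKY20]{HKY20} A. Hoshi, M. Kang, A. Yamasaki, {\em Degree three unramified cohomology groups and Noether's problem for groups of order $243$}, J. Algebra {\bf 544} (2020), 262--301.

\bibitem[JS18]{JS18} U. Jezernik, J. S\'anchez, {\em Irrationality of generic quotient varieties via Bogomolov multipliers}, arXiv:1811.01851.

\bibitem[KS00]{KS00} B. Kahn, R. Sujatha, {\em Motivic cohomology and unramified cohomology of quadrics}, J. Eur. Math. Soc. {\bf 2} (2000), 145--177.

\bibitem[KM13]{KM13} N. Karpenko, A. Merkurjev, {\em On standard norm varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 46} (2013), 175--214.

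\bibitem[Mer08]{Mer08} A. Merkurjev, {\em Unramified elements in cycle modules}, J. Lond. Math. Soc. (2) {\bf 78} (2008), 51--64.

\bibitem[MS10]{MS10} A. Merkurjev, A. Suslin, {\em Motivic cohomology of the simplicial motive of a Rost variety}, J. Pure Appl. Algebra {\bf 214} (2010), 2017--2026.

\bibitem[OVV07]{OVV07} D. Orlov, A. Vishik, V. Voevodsky, {\em An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. (2) {\bf 165} (2007), 1--13.

\bibitem[Pey93]{Pey93} E. Peyre, {\em Unramified cohomology and rationality problems}, Math. Ann. {\bf 296} (1993), 247--268.

\bibitem[Pey08]{Pey08} E. Peyre, {\em Unramified cohomology of degree $3$ and Noether's problem}, Invent. Math. {\bf 171} (2008), 191--225.

\bibitem[Sal84]{Sal84} D. J. Saltman, {\em Noether's problem over an algebraically closed field}, Invent. Math. {\bf 77} (1984), 71--84.

\bibitem[Sch19]{Sch19} S. Schreieder, {\em On the rationality problem for quadric bundles}, Duke Math. J. {\bf 168} (2019), 187--223.

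\bibitem[SJ06]{SJ06} A. Suslin, S. Joukhovitski, {\em Norm varieties}, J. Pure Appl. Algebra {\bf 206} (2006), 245--276.

\bibitem[Voe11]{Voe11} V. Voevodsky, {\em On motivic cohomology with $\mathbf{Z}/l$-coefficients}, Ann. of Math. (2) {\bf 174} (2011), 401--438.

\end{thebibliography}
\end{document}
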